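\documentclass{article}
\usepackage{amsmath,amssymb}
\title{Effective freeness for determinants of ample vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{ex}[tm]{Example}
\newtheorem{defi}[tm]{Definition}
\newtheorem{qu}[tm]{Question}

\newcommand\OO{{\cal O}}
\newcommand\VV{{\cal V}}
\newcommand\JJ{{\cal J}}
\newcommand\CC{{\mathbb C}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\PP{{\mathbb P}}
\newcommand\cc{{\mathfrak c}}
\newcommand\ep{\epsilon}
\newcommand\lct{{\rm lct}}
\newcommand\ord{{\rm ord}}
\newcommand\Nklt{{\rm Nklt}}
\newcommand\pf{\noindent{\em Proof.} }
\newcommand\fin{{\hspace*{\fill}$\Box$}\medskip}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an ample vector bundle of rank $r$ on a complex projective
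manifold $X$ of dimension $n$. We prove that $K_X+m\det E$ is free and
separates points as soon as $m\geq 330\,(2n/r+\log_2 2n)$. Thus the bound in
Fujita's Freeness Conjecture can be divided by the rank, up to a constant
factor and a logarithmic term. The order of growth is optimal for
$r\leq n/\log_2 2n$. The proof rests on a lower bound for the degrees of
$\det E$ and on a procedure which halves the dimension of a log canonical
center. As applications we obtain bounds of order $\log n$ for 1) the
freeness and injectivity of the pluricanonical maps of manifolds with ample
cotangent bundle, and 2) the pluricanonical embeddings of compact K\"ahler
manifolds of negative curvature.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper is about the influence of the rank of an ample vector bundle on the
base points of the adjoint linear systems of its determinant.

\bigskip
I begin by recalling what happens in rank one. Let $L$ be an ample line bundle
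on a projective manifold $X$ of dimension $n$. Fujita \cite{fu} conjectured
that $K_X+mL$ is free for $m\geq n+1$. Angehrn and Siu \cite{as} obtained a
bound quadratic in $n$; an algebraic treatment, with a more flexible numerical
criterion, is in Koll\'ar's notes \cite{ko}. The order of growth was lowered
to $n^{4/3}$ in \cite{he}, to $n\log\log n$ in \cite{gl} and to $n$ in
\cite{han}. A proof of the conjecture itself is given in the recent preprint
\cite{oai}.

Now let $E$ be an ample vector bundle of rank $r$. Its degree on a rational
curve is at least $r$. By Mori theory, $K_X+m\det E$ is therefore nef when
$mr\geq n+1$. This remark underlies the adjunction theory of vector bundles;
see \cite{yz} and \cite{abw}. As far as nefness goes, $\det E$ is worth $r$
ample line bundles.

\begin{qu}
\label{q}
Is the same true of freeness? That is, is $K_X+m\det E$ free for $m$ of the
order of $1+n/r$?
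\end{qu}

The literal condition $mr\geq n+1$ is insufficient, even on curves (Example
\ref{sharp}). The difficulty is that $\det E$ need not be divisible, and may
have degree one on a curve however large $r$ is. For an arbitrary ample $E$,
the best bound I know of in the literature is $m\geq n+1$. It comes from
\cite{oai} and makes no use of the rank.

\medskip
Here is a special case of Theorem \ref{main}.

\medskip
\noindent
{\bf Effective freeness.}
{\em If $E$ is ample of rank $r$, then $K_X+m\det E$ is free and separates
points for every
$$
m\geq 330\left(\frac{2n}{r}+\log_2 2n\right).
$$}

This answers Question \ref{q} affirmatively in the range $r\leq n/\log_22n$.
For larger ranks it falls short of a full answer by the logarithmic term, and
I do not know whether that term is needed. The constant has not been
optimized, so the improvement over $n+1$ occurs only when $n$ and $r$ are
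large.

Taking $E=\Omega^1_X$, one finds that on a manifold with ample cotangent
bundle $|mK_X|$ defines an injective morphism for $m\geq 331(\log_2n+3)$. If
$X$ is K\"ahler with negative sectional curvature, then this morphism is an
embedding. Results on very ampleness under curvature hypotheses, such as
\cite{ht} and \cite{ye}, involve a lower bound for the injectivity radius. No
such bound is required here.

\bigskip
There are two ingredients. The first one is the inequality
$$
(\det E)^d\cdot W\ \geq\ r^d\Big/\binom{d+r-1}{d},
$$
valid for every subvariety $W$ of dimension $d$. It is obtained by counting
the sections of the symmetric powers of the last Harder-Narasimhan quotient of
$E_{|W}$. The count follows the pattern of the Le Potier-Simpson estimate
(\cite{hl}, \S3.3). A link between stability and numerical lower bounds for
ample bundles appears in Hacon's paper \cite{ha}.

The inequality says nothing new about curves and becomes strong as $d$ grows.
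Fed into Koll\'ar's criterion, which pays once for each dimension, it gives a
bound of order $n+n^2/r$. The second ingredient is a criterion which pays only
once for each power of two. Its proof adapts the method of \cite{oai}. From
that paper I take the minimization of an exponential sum over valuations and
bases, the variation along the center, the use of a uniform bound for Hilbert
functions, the specialization by means of flags, and the passage from a
minimizer to a divisor. Here the minimization takes place over a log canonical
center constructed earlier, and it involves sections of many degrees at once.
Its outcome is a new center of at most half the dimension. No theorem of
\cite{oai} is assumed.

\bigskip
The sections are arranged in this way.

\noindent
\S{\bf \ref{prel}} collects the standard facts which are used.
\S{\bf \ref{deg}} proves the inequality for the degrees.
\S{\bf \ref{cut}} contains the criterion, Theorem \ref{crit}; the main step is
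Proposition \ref{half}.
\S{\bf \ref{eff}} derives the effective statements, first for arbitrary ample
bundles and then for the cotangent bundle.

\section{Notation and preliminaries}
\label{prel}
We work over $\CC$. Varieties are irreducible. We write $\PP(E)$ for the
bundle of one-dimensional quotients of $E$ and $\xi$ for its tautological
class. The letter $e$ is reserved for the base of the natural logarithm. Our
references for singularities of pairs and for multiplier ideals are \cite{ko}
and \cite{la}. We abbreviate log canonical to lc and Kawamata log terminal to
klt. If $\Delta$ is an effective $\QQ$-divisor on a manifold, then
$\Nklt(\Delta)$ is the zero set of the multiplier ideal $\JJ(\Delta)$.

\medskip
\noindent
{\bf Valuations.}
Let $Y$ be a projective manifold and $B$ a $\QQ$-divisor on it, not
necessarily effective. By a {\em valuation} we mean a quasi-monomial valuation
of $\CC(Y)$, the trivial one included; see \cite{jm}, \S\S3--5. Such a $v$ is
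described by a smooth birational model $Y'$, a simple normal crossing divisor
$\sum F_j$ supporting the crepant transform $B'$ of $B$, a component $Z$ of
the intersection of some of the $F_j$, and positive weights $w_j$ attached to
those $F_j$. Its log discrepancy is
$$
a(v)=\sum w_j\,(1-{\rm coeff}_{F_j}B').
$$
Given a log resolution of $B$ and of finitely many effective divisors, every
valuation can be {\em retracted} to one which is monomial on that resolution.
The retraction does not change the values on the given divisors, does not
increase $a$, and can only enlarge the center. Log canonical thresholds are
the infima of the ratios $a(v)/v(\cc)$.

\medskip
\noindent
{\bf Connectedness} (\cite{ko}, Theorem 7.4).
Let $\mu:X'\to X$ be a projective birational morphism of manifolds. Let
$\Theta$ be a $\QQ$-divisor on $X'$ with simple normal crossings and
exceptional negative part, such that $-(K_{X'}+\Theta)$ is $\mu$-nef. Then the
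union of the components with coefficient $\geq1$ meets each fiber of $\mu$ in
a connected set.

\medskip
\noindent
{\bf Semicontinuity} (\cite{dk}, Theorem 3.1; \cite{mu}, Theorem 4.9).
Let $\{\cc_t\}_{t\in T}$ be an algebraic family of non-zero ideals on a
manifold $X$, $\Delta$ an effective $\QQ$-divisor and $c>0$ a rational number.
The set of $(y,t)\in X\times T$ such that $(X,\Delta+c\cdot\cc_t)$ is not klt
at $y$ is Zariski closed.

\medskip
\noindent
{\bf Semistability.}
On a normal polarized variety, a slope-semistable torsion-free sheaf remains
semistable on a general complete intersection curve of sufficiently high
degree (\cite{fl}). On a smooth curve, symmetric powers of semistable bundles
are semistable. A semistable bundle $G$ of slope $\mu$ on a curve has no
sections if $\mu<0$. Twisting down by $\lfloor\mu\rfloor+1$ points shows that
$h^0(G)\leq(\mu+1)\,{\rm rank}\,G$ if $\mu\geq0$.

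\section{The degrees of the determinant}
\label{deg}
\subsection{The basic inequality}

\begin{pr}
\label{degree}
Let $E$ be an ample vector bundle of rank $r$ on a projective variety $W$ of
dimension $d\geq1$. Then
$$
(\det E)^d\ \geq\ \frac{r^d}{\binom{d+r-1}{d}}\ \geq\
\left(\frac{d}{e\,(1+d/r)}\right)^d .
$$
\end{pr}

\pf
The second inequality follows from $\binom{N}{d}\leq(eN/d)^d$. For the first
one we may replace $W$ by its normalization. Put $A:=\det E$. Let $Q$ be the
last quotient in the Harder-Narasimhan filtration of $E$ with respect to $A$.
It is torsion-free and semistable, of some rank $q\leq r$, and
$$
\frac{c_1(Q)\cdot A^{d-1}}{q}\leq\frac{A^d}{r}.
$$
Let $U$ be the open set where $W$ is smooth and $Q$ is locally free. Its
complement has codimension at least two.

The closure of $\PP(Q_{|U})$ in $\PP(E)$ is a variety of dimension $d+q-1$ on
which $\xi$ is ample, hence of degree at least one. The sections of $k\xi$ on
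it inject into $H^0(U,S^kQ)$. Therefore, as $k\to\infty$,
\begin{equation}
\label{low}
h^0(U,S^kQ)\geq(1+o(1))\,\frac{k^{d+q-1}}{(d+q-1)!}.
\end{equation}

We claim that
\begin{equation}
\label{up}
h^0(U,S^kQ)\leq(1+o(1))\,\frac{k^{q-1}}{(q-1)!}\cdot
\frac{A^d}{d!}\left(\frac kr\right)^d .
\end{equation}
For $d=1$ this is the bound recalled in \S\ref{prel}. Let $d\geq2$. For
$b\gg0$, the intersection of $d-1$ general members of $|bA|$ is a smooth curve
$C\subset U$ on which $Q$ is semistable. Put $\delta:=A\cdot C=b^{d-1}A^d$.
Then $S^kQ_{|C}$ is semistable of slope at most $k\delta/r$. Filter
$H^0(U,S^kQ)$ by the order of vanishing along $C$. The sheaf
${\cal I}_C^j/{\cal I}_C^{j+1}$ is a sum of $\binom{j+d-2}{d-2}$ copies of
$\OO_C(-jbA)$, so that
$$
h^0(U,S^kQ)\leq\binom{k+q-1}{q-1}\sum_{0\leq j\leq k/(rb)}
\binom{j+d-2}{d-2}\left(\Big(\frac kr-jb\Big)\delta+1\right).
$$
The sum is asymptotic to $b\delta\,(k/(rb))^d/d!$, which proves (\ref{up}).

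Comparing (\ref{low}) with (\ref{up}) gives $A^d\geq r^d/\binom{d+q-1}{d}$.
Since $q\leq r$, we are done.
\fin

\begin{ex}
{\rm
The first bound equals $d!/\prod_{j<d}(1+j/r)$ and tends to $d!$ as
$r\to\infty$. This limit is optimal. Indeed, the high symmetric products of a
curve of genus $d$ are the projectivizations of ample bundles on its Jacobian.
These bundles have arbitrarily large rank and their determinant is a principal
polarization; see \cite{la}, \S6.3.C and \S7.2.C.
}
\end{ex}

\section{Cutting down log canonical centers}
\label{cut}
\subsection{The criterion}
Throughout \S\ref{cut} we fix the following data:

\smallskip
- a projective manifold $X$ of dimension $n$, a point $x\in X$ and an ample
line bundle $A$;

- an effective $\QQ$-divisor $\Delta_0$ such that $(X,\Delta_0)$ is klt at
$x$;

- positive numbers $\rho(1)\leq\rho(2)\leq\ldots\leq\rho(n)$ such that
\begin{equation}
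\label{hyp}
A^d\cdot W\geq\left(\frac{d}{\rho(d)}\right)^d
\end{equation}
for every subvariety $W$ through $x$ of dimension $d\geq1$.

\begin{tm}
\label{crit}
For every $\ep>0$ there is an effective $\QQ$-divisor $D\sim_{\QQ}tA$ with
$$
t<\ep+60\sum_{0\leq i\leq\log_2n}\rho\big(\lfloor n/2^i\rfloor\big)
$$
such that $x$ is an isolated point of $\Nklt(\Delta_0+D)$.
\end{tm}

The corresponding quantity in \cite{ko}, Theorems 5.8 and 6.4, is
$\sum_{d=1}^n\rho(d)$.

The statement is unaffected if $A$ is replaced by $bA$ and $\rho$ by $\rho/b$.
We thus assume, for the rest of \S\ref{cut}, that $X$ is embedded in a
projective space and that $A=\OO_X(1)$.

\subsection{Admissible divisors}

\begin{defi}
An effective $\QQ$-divisor $D$ is admissible with center $W$ in either of the
following cases:

{\rm (i)} $D=0$ and $W=X$;

{\rm (ii)} $(X,\Delta_0+D)$ is lc at $x$, it has exactly one lc place whose
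center contains $x$, and $W$ is that center.
\end{defi}

The next two lemmas are standard. We prove them in the form in which they are
needed.

\begin{lm}
\label{tie}
{\rm (Tie-breaking)}
Let $D\sim_{\QQ}tA$ be effective. Assume that $(X,\Delta_0+D)$ is lc at $x$
and has an lc center $W'\ni x$. For every $\ep>0$ there is an admissible
$D'\sim_{\QQ}t'A$, with $t'<t+\ep$, whose center lies in $W'$.
\end{lm}

\pf
Let $\mu:X'\to X$ be a log resolution of $\Delta_0+D$ and of ${\cal I}_{W'}$
which extracts an lc place with center $W'$. Let $F_j$ be the components of
the resulting normal crossing divisor, $a_j$ their log discrepancies and
$\delta_j:=\ord_{F_j}D$. Let $\Sigma$ be the set of $j$ with $x\in\mu(F_j)$
and $a_j=0$. We have $\delta_j>0$ for $j\in\Sigma$, because $(X,\Delta_0)$ is
klt at $x$.

Write ${\cal I}_{W'}\OO_{X'}=\OO_{X'}(-G_1)$ and choose an effective
exceptional $G_0$ with $-G_0$ $\mu$-ample. Set
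$$
G=\sum g_jF_j:=G_0+qG_1+\sum\ep_jF_j,
$$
where $q\gg0$ and the $\ep_j$ are small general positive rationals. Then $-G$
is $\mu$-ample, the ratio $g_j/\delta_j$ attains its maximum over $\Sigma$ at
a single index $j_0$, and $\mu(F_{j_0})\subseteq W'$.

For $b\gg0$ choose a general effective $H\sim_{\QQ}b\mu^*A-G$. Then
$H+G=\mu^*D_1$ for an effective $D_1\sim_{\QQ}bA$. Put
$c:=\delta_{j_0}/g_{j_0}$ and $D':=(1-\eta)D+\eta cD_1$. The new log
discrepancy of $F_j$ is $a_j+\eta(\delta_j-cg_j)$. For small rational
$\eta>0$ it is zero for $j=j_0$, and positive for every other $j$ with
$x\in\mu(F_j)$.
\fin

Let $D$ be admissible with center $W$ and put $\Delta:=\Delta_0+D$. We attach
to it a pair $(Y,B)$, a surjection $f:Y\to W$ and a neighborhood $U$ of $x$ in
$X$.

In case (i), $(Y,B):=(X,\Delta_0)$, $f$ is the identity and $U$ is the klt
locus. In case (ii), take a log resolution $\mu:X'\to X$ and write
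$K_{X'}+\Delta'=\mu^*(K_X+\Delta)$. Let $Y\subset X'$ be the lc place,
$B:=(\Delta'-Y)_{|Y}$ and $f:=\mu_{|Y}$. Choose $U$ so that all the other
components of $\Delta'$ meeting $\mu^{-1}(U)$ have coefficient $<1$.

For $y\in U\cap W$, let $\VV_y$ be the set of valuations on $Y$ whose center
meets $f^{-1}(y)$. From now on $a(v)$ is the log discrepancy with respect to
$(Y,B)$. It is positive for every non-trivial $v\in\VV_y$. The image in $W$ of
the center of $v$ is denoted by $W_v$.

\begin{lm}
\label{adj}
{\rm (Adjunction)}
Let $y\in U\cap W$ and let $\cc\subset\OO_X$ be an ideal which vanishes at $y$
but not identically on $W$. Then
$$
c:=\lct_y(X,\Delta;\cc)=\min_{v\in\VV_y,\ v(\cc)>0}\frac{a(v)}{v(\cc)}.
$$
The minimum is attained by some $v$ for which $W_v$ is an lc center of
$(X,\Delta+c\cdot\cc)$.
\end{lm}

\pf
Only case (ii) needs an argument. After further blow-ups, which replace
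$(Y,B)$ by a crepant model, we have $\cc\OO_{X'}=\OO_{X'}(-G)$ and
$\Theta:=\Delta'+cG$ has simple normal crossings. The coefficients of $\Theta$
are at most one near $\mu^{-1}(y)$. Restricting to $Y$ gives
$a(v)\geq c\,v(\cc)$ on $\VV_y$.

By the definition of $c$, some component other than $Y$ has coefficient one in
$\Theta$ and meets $\mu^{-1}(y)$. By connectedness, one such component $F$
meets $Y$ at a point over $y$. Its coefficient in $\Delta'$ is less than one,
so it occurs in $G$. The component of $F\cap Y$ through that point defines the
required valuation.
\fin

\subsection{Halving the dimension}

\begin{pr}
\label{half}
Let $D$ be admissible, with center $W$ of dimension $p\geq1$, and let $\ep>0$.
There is an effective $D_1\sim_{\QQ}t_1A$, with $t_1<60\rho(p)+\ep$, such that
$(X,\Delta_0+D+D_1)$ is lc at $x$ and has an lc center through $x$ of
dimension at most $p/2$.
\end{pr}

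\pf
Put $\tau:=60\rho(p)$. Let $R=\bigoplus R_j$ be the homogeneous coordinate
ring of $W$, and fix a linear form $s_*$ with $s_*(x)\neq0$. Let $k$ and $J$
be positive integers. By a {\em basis} we mean a homogeneous basis $s=(s_i)$
of $\bigoplus_{j\leq J}R_j$; the degree of $s_i$ is denoted by $j_i$. For a
valuation $v$ and a real number $\beta\geq0$ set
$$
\Psi_k(v,\beta,s):=a(v)+\tau\beta+
\log\sum_i\exp\left(-\frac{v(s_i)+\beta j_i}{k}\right).
$$
Let $\psi(k)$ be the infimum over $v\in\VV_x$, $\beta\geq0$ and all bases.

\medskip
\noindent
STEP I. {\em The infimum is attained.}

\noindent
The element of degree zero contributes $1$ to the sum. Hence
\begin{equation}
\label{proper}
\Psi_k(v,\beta,s)\geq a(v)+\tau\beta\geq0 .
\end{equation}
For each basis choose a log resolution of $B$ and of the divisors of the $s_i$
on $Y$. By retraction it is enough to consider valuations which are monomial
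on it, along a stratum meeting the fiber over $x$. For such a stratum,
$$
a(v)=\sum_ja_jw_j,\qquad v(s_i)=\sum_jb_{ij}w_j,\qquad w_j\geq0,
$$
with all $a_j>0$. By (\ref{proper}), $\Psi_k$ is a proper continuous function
of $(w,\beta)$. It has a minimum, which depends only on the array
$(a_j,b_{ij})$.

The resolutions can be chosen so that only finitely many arrays occur. Indeed,
the bases form an algebraic variety. Over the generic point of any subvariety
of it we may choose a log resolution. By generic smoothness, this spreads out
to log resolutions of the fibers over a dense open set, with multiplicities
and discrepancies taken from a finite list. Noetherian induction completes
the step.

\medskip
\noindent
STEP II. {\em The choice of $k$ and $J$.}

\noindent
The trivial valuation and $\beta=1$ give $\psi(k)\leq(p+1)\log k+C_0$, with
$C_0$ independent of $k$ and $J$. Let $k_0$ be a large integer. How large will
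be specified in Step III, in terms of $p$ and $\rho$ only. Choose $N$ with
$$
N(p+2)\log2>(p+1)\log(2^Nk_0)+C_0,
$$
and then choose $J$ very large compared with $2^Nk_0$. Since $\psi\geq0$,
there is $k\in\{2k_0,4k_0,\ldots,2^Nk_0\}$ such that
$\psi(k)-\psi(k/2)\leq(p+2)\log2$.

Fix this $k$ and a minimizer $(v,\beta,s)$. We have
$$
\psi(k/2)\leq\Psi_{k/2}(v/2,\beta/2,s)=\psi(k)-\frac{a(v)+\tau\beta}{2},
$$
and therefore
\begin{equation}
\label{beta}
\tau\beta\leq2(p+2)\log2 .
\end{equation}

Give the index $i$ a {\em mass} $\omega_i$ proportional to
$\exp(-(v(s_i)+\beta j_i)/k)$, with $\sum\omega_i=1$. The right derivative of
$\Psi_k$ in $\beta$ is non-negative, that is,
\begin{equation}
\label{mean}
\sum\omega_ij_i\leq\tau k .
\end{equation}
The basis $s$ is adapted to the filtration of each $R_j$ by the values of $v$;
otherwise an adapted basis would lower $\Psi_k$.

\medskip
Put $W':=W_v$ and $d:=\dim W'$. In the next two steps we prove that
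$d\leq p/2$. Assume, on the contrary, that $d>p/2$.

\medskip
\noindent
STEP III. {\em For $y\in W'$ general, there are $v'\in\VV_y$ and a basis $s'$
with $\Psi_k(v',\beta,s')<\psi(k)$.}

\noindent
Put $\sigma:=d/\rho(d)$ and $l:=\lceil14dk/\sigma\rceil$. We have $p+2\leq3d$
and $\tau\geq60d/\sigma$. So (\ref{beta}) gives $\beta\leq(\log2)\sigma/10$.
Since $1.4\log2<1$, for $k_0$ large we get
$$
\beta l/k\leq d .
$$

Let $h$ be the value at $l$ of the Hilbert function of $W'$. By (\ref{hyp}),
the degree of $W'$ is at least $\delta:=\lceil\sigma^d\rceil$. If
$z_0,\ldots,z_{d+1}$ are general linear forms, then
$1,z_{d+1},\ldots,z_{d+1}^{\delta-1}$ are linearly independent over
$\CC[z_0,\ldots,z_d]$ on $W'$. Hence $h\geq\delta\,(l-\delta)^d/d!$, a bound
which depends on $W'$ only through $d$. Since $3e/14<0.59$, for $k_0$ large we
get
\begin{equation}
\label{ratio}
\binom{3dk+d-1}{d}\,\frac{e^d}{h}\leq0.6 .
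\end{equation}

Let $v$ be monomial along the stratum $Z$, in local equations $x_j$. The
graded ring of the local ring of $Z$ with respect to $v$ is $\CC(Z)[x_j]$, and
it contains the field $\CC(W')$. Let $G_{j,\lambda}$ be the image of
$$
\{g\in R_j:\ v(g)\geq\lambda\}
$$
in the piece of weight $\lambda$, under $g\mapsto g/s_*^j$. For $j\leq J$ its
dimension is the number of indices $i$ with $(j_i,v(s_i))=(j,\lambda)$. Let
$r_{j,\lambda}$ be the dimension of its span over $\CC(W')$. Multiplication by
$R_l$ shows that
$$
\dim_{\CC}G_{j+l,\lambda}\geq h\,r_{j,\lambda}.
$$
Consequently
\begin{equation}
\label{rank}
\sum_{j\leq J-l,\ \lambda}r_{j,\lambda}\,e^{-(\lambda+\beta j)/k}\ \leq\
\frac{e^d}{h}\sum_ie^{-(v(s_i)+\beta j_i)/k}.
\end{equation}

In each $G_{j,\lambda}$ choose $r_{j,\lambda}$ elements which form a basis of
the span. Let $z\in Z$ be general and let $y\in W'\cap U$ be its image. The
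coordinates of the elements of $G_{j,\lambda}$ with respect to the chosen ones
are functions on $W'$, regular at the smooth point $y$. Let $G'_{j,\lambda}$
be the subspace where all the coordinates vanish at $y$ to order at least
$3dk$. Its codimension is at most $r_{j,\lambda}\binom{3dk+d-1}{d}$.

Extend a basis of each $G'_{j,\lambda}$ to one of $G_{j,\lambda}$, and lift
these to $R_j$. We obtain a basis $s'$ with the same degrees, the same values
under $v$ and the same masses as $s$. Call an index {\em good} if it comes
from some $G'_{j,\lambda}$. By (\ref{ratio}) and (\ref{rank}), the indices of
degree at most $J-l$ which are not good have total mass at most $0.6$. By
(\ref{mean}), the indices of degree greater than $J-l$ have total mass at most
$\tau k/(J-l)$, which is less than $0.05$ by the choice of $J$. So the good
indices have total mass $\omega>1/3$.

Since $z$ is general, $Z\to W'$ is smooth at $z$, and near $z$ the crepant
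transform of $B$ is supported on the divisors $x_j=0$. Choose local functions
$t_1,\ldots,t_d$ whose restrictions to $Z$ are the pull-backs of parameters of
$W'$ at $y$. Let $v_\eta\in\VV_y$ be the monomial valuation with the old
weights on the $x_j$ and weight $\eta>0$ on each of $t_1,\ldots,t_d$. Then
$$
a(v_\eta)=a(v)+\eta d,\qquad v_\eta(s'_i)\geq v(s'_i)\quad\mbox{for all }i.
$$
If $i$ is good, then the terms of $s'_i$ of lowest $v$-weight have
coefficients in $(t_1,\ldots,t_d)^{3dk}$. The weights of the remaining terms
exceed $v(s'_i)$ by a fixed positive amount. Thus
$v_\eta(s'_i)\geq v(s'_i)+3dk\eta$ for $\eta$ small, and
$$
\Psi_k(v_\eta,\beta,s')\leq\psi(k)+\eta d\,(1-3\omega)+O(\eta^2)<\psi(k).
$$

\medskip
\noindent
STEP IV. {\em Specialization to $x$.}

\noindent
Given $y$, $v'$ and $s'$ as in Step III, choose rational numbers
$\alpha>a(v')$ and $0\leq\lambda_i\leq v'(s'_i)$ such that
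\begin{equation}
\label{less}
\alpha+\tau\beta+\log\sum_ie^{-(\lambda_i+\beta j_i)/k}<\psi(k).
\end{equation}
Some $\lambda_i$ is positive, for otherwise the trivial valuation would
contradict the definition of $\psi(k)$. Order the basis so that the
$\lambda_i$ are non-increasing within each degree.

Let $T$ be the product of the complete flag varieties of $R_0,\ldots,R_J$.
Fix linear liftings of the $R_j$ to spaces of forms on the ambient projective
space. For $t\in T$, the index $i$ singles out a member of the flag in
$R_{j_i}$. Let ${\mathfrak b}_{i,t}\subseteq\OO_X$ be the ideal generated by
its lifting. For a sufficiently divisible integer $M$ put
$$
\cc_t:=\sum_{\lambda_i>0}{\mathfrak b}_{i,t}^{\,M/\lambda_i}.
$$
A valuation $u$ satisfies $u(\cc_t)\geq M$ exactly when one, or equivalently
every, basis $s''$ adapted to $t$ satisfies $u(s''_i)\geq\lambda_i$ for all
$i$.

For the point $t$ defined by $s'$, Lemma \ref{adj} gives
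$\lct_y(X,\Delta;\cc_t)<\alpha/M$. Hence, for some integer $\nu\geq2$, the
pair
\begin{equation}
\label{pair}
\Big(X,\ \big(1-\tfrac1\nu\big)\Delta+\tfrac{\alpha}{M}\cdot\cc_t\Big)
\end{equation}
is not klt at $y$.

Fix $(\lambda,\alpha,M,\nu)$. The set of points of $X$ at which (\ref{pair})
fails to be klt for some $t\in T$ is closed, by semicontinuity and because $T$
is projective. We have shown that countably many such sets cover a dense open
subset of $W'$. One of them must contain $W'$, and hence $x$.

For these data and a suitable $t$, the pair (\ref{pair}) is not klt at $x$,
whereas $(X,(1-1/\nu)\Delta)$ is. It follows that
$\lct_x(X,\Delta;\cc_t)\leq\alpha/M$. Lemma \ref{adj} yields $u\in\VV_x$ with
$u(\cc_t)=M$ and $a(u)\leq\alpha$. If $s''$ is adapted to $t$, then
(\ref{less}) gives $\Psi_k(u,\beta,s'')<\psi(k)$, which is absurd.

We conclude that $d\leq p/2$. In particular, $v$ is not trivial.

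\medskip
\noindent
STEP V. {\em Construction of $D_1$.}

\smallskip
\noindent
CLAIM. For every $u\in\VV_x$ there is a probability vector $(q_i)$ with
$$
\sum q_i\,v(s_i)\geq k\,a(v),\qquad \sum q_i\,j_i\leq k\tau,\qquad
\sum q_i\,u(s_i)\leq k\,a(u).
$$
If not, the separation of convex sets gives
$\theta_1,\theta_2,\theta_3\geq0$ such that, for all $i$,
$$
\theta_1\Big(a(v)-\frac{v(s_i)}k\Big)+\theta_2\Big(\frac{j_i}k-\tau\Big)+
\theta_3\Big(\frac{u(s_i)}k-a(u)\Big)>0 .
$$
These inequalities are strict and finite in number. So we may assume that
$\theta_1>0$, and then that $\theta_1=1$. They now say that each term of the
sum $\exp\Psi_k(\theta_3u,\beta+\theta_2,s)$ is smaller than the corresponding
term of $\exp\Psi_k(v,\beta,s)$. This contradicts minimality, and the claim
holds.

\smallskip
Let the ideal of $W'$ be generated by forms of degree at most $g$. Choose
positive rationals $\kappa$ and $\eta$ with
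$$
\eta+\kappa g<\ep,\qquad \eta\,a(v)<\kappa\,v({\cal I}_{W'}).
$$
Lift the $s_i$ to forms on the ambient space. For a large and divisible integer
$b$, let $\mathfrak a$ be the ideal generated by the monomials
$\prod s_i^{n_i}$ such that
$$
\sum n_i\,v(s_i)\geq bk\,a(v),\qquad \sum n_i\,j_i\leq bk(\tau+\eta).
$$
Clearly $v({\mathfrak a})\geq bk\,a(v)$. Since $(Y,B)$ is klt over $U$, there
is a constant $C_1$ with $\sum_iu(s_i)\leq C_1a(u)$ for all $u\in\VV_x$. Take
$b$ so large that $bk\eta\geq\max(C_1,\sum j_i)$. Given $u$, the exponents
$n_i:=\lceil bq_i\rceil$ provided by the claim are then allowed, and they show
that
$$
u({\mathfrak a})\leq(1+\eta)\,bk\,a(u)\qquad\mbox{for all }u\in\VV_x .
$$

Put $\cc:={\mathfrak a}\cdot{\cal I}_{W'}^{\,bk\kappa}$. Then
$v(\cc)>(1+\eta)bk\,a(v)$, while $u(\cc)\leq(1+\eta)bk\,a(u)$ whenever
$W_u\not\subseteq W'$. By Lemma \ref{adj}, the threshold
$c:=\lct_x(X,\Delta;\cc)$ is less than $1/(bk)$, and $(X,\Delta+c\cdot\cc)$
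has an lc center through $x$ contained in $W'$.

After multiplying the generators by powers of $s_*$, we see that $\cc$ is
generated near $x$ by forms of a single degree, at most
$bk(\tau+\eta+\kappa g)$. Let $H$ be a general member of the linear system
they span. Since $c<1$, Bertini's Theorem on a log resolution shows that
$(X,\Delta+cH)$ is lc at $x$, with the same lc centers through $x$ as
$(X,\Delta+c\cdot\cc)$. Take $D_1:=cH$.
\fin

\noindent
{\em Proof of Theorem \ref{crit}.}
Start with $D=0$. Apply Proposition \ref{half} and then Lemma \ref{tie}, and
repeat as long as the center has positive dimension. After $i$ rounds the
center has dimension at most $\lfloor n/2^i\rfloor$. As $\rho$ is
non-decreasing, the next round adds at most $60\rho(\lfloor n/2^i\rfloor)$ to
$t$, plus an arbitrarily small amount. The process ends with an admissible
divisor whose center is $\{x\}$. For this divisor $x$ is an isolated point of
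$\Nklt(\Delta_0+D)$.
\fin

\section{Effective results}
\label{eff}
\subsection{Ample vector bundles}
Let $X$ be a projective manifold of dimension $n$ and $E$ an ample vector
bundle of rank $r$ on $X$. Define
$$
\Lambda(n,r):=\frac{2n}{r}+\log_22n .
$$

\begin{pr}
\label{isol}
Let $\Delta_0$ be an effective $\QQ$-divisor which is klt at $x$. There is an
effective $D\sim_{\QQ}t\det E$, with $t<164\,\Lambda(n,r)$, such that $x$ is
an isolated point of $\Nklt(\Delta_0+D)$.
\end{pr}

\pf
By Proposition \ref{degree}, condition (\ref{hyp}) holds for $A=\det E$ with
$\rho(d)=e(1+d/r)$. The sum in Theorem \ref{crit} is at most $e\Lambda(n,r)$,
and $60e<164$.
\fin

\begin{tm}
\label{main}
Let $P$ be a nef line bundle, and let $k\geq0$ and $m\geq330\,\Lambda(n,r)$ be
integers. Put
$$
V:=K_X\otimes S^kE\otimes(\det E)^{\otimes m}\otimes P .
$$
Then $V$ is generated by its global sections, and the evaluation map
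$H^0(X,V)\to V_x\oplus V_y$ onto the fibers is surjective for all $x\neq y$.
\end{tm}

\pf
Let $D\sim_{\QQ}t\det E$ be effective, with $t\leq m-1$. Let
$\pi:\PP(E)\to X$ be the projection. The class
$$
(k+r)\xi+\pi^*\big((m-1-t)\det E+P\big)
$$
is ample, and $\JJ(\pi^*D)=\pi^*\JJ(D)$ because $\pi$ is smooth. We have
$K_{\PP(E)}=-r\xi+\pi^*(K_X+\det E)$. So the Nadel Vanishing Theorem on
$\PP(E)$ gives
$$
H^1(X,V\otimes\JJ(D))=0 .
$$
Hence a section of $V$ can be prescribed at an isolated point of $\Nklt(D)$
and made to vanish on the rest of $\Nklt(D)$. This applies whenever
$t<328\,\Lambda(n,r)$.

Let $D_1$ be given by Proposition \ref{isol} for the point $x$ and
$\Delta_0=0$. It shows that $V$ is generated at $x$, which was arbitrary.

Let $y\neq x$. If $y\in\Nklt(D_1)$, then the sections vanishing at $y$
generate $V_x$. Otherwise apply Proposition \ref{isol} at $y$ with
$\Delta_0=D_1$, and call the result $D_2$. The set $\Nklt(D_1+D_2)$ contains
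$x$ and has $y$ as an isolated point, so the sections vanishing at $x$
generate $V_y$. In both cases the surjectivity follows from global generation.
\fin

\begin{ex}
\label{sharp}
{\rm
1) If $X=\PP^n$ and $E=\OO(1)^{\oplus r}$, then $K_X+m\det E$ has no sections
for $m<(n+1)/r$. So the bound in Theorem \ref{main} is optimal up to an
absolute factor when $r\leq n/\log_22n$.

\noindent
2) On a curve of positive genus there are stable bundles of every rank with
determinant $\OO(x)$. They are ample, and $x$ is a base point of
$K_X+\det E$. Thus no hypothesis on the rank alone allows one to take $m=1$.
}
\end{ex}

\subsection{Pluricanonical systems}
Note that $\Lambda(n,n)=\log_2n+3$. Theorem \ref{main}, applied to
$E=\Omega_X^1$ with $k=0$, gives the following.

\begin{cor}
\label{cot}
If $X$ has ample cotangent bundle, then $|mK_X|$ is free and separates points
for every $m\geq331(\log_2n+3)$.
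\end{cor}

In negative curvature the tangent directions can be reached on the universal
cover. The device of taking the Poincar\'e series of a product of two
$L^2$-sections is due to Gromov \cite{gr} and was developed by Koll\'ar
\cite{kos}.

\begin{tm}
\label{neg}
Let $X$ be a compact K\"ahler manifold of dimension $n$ with negative
sectional curvature. Then $mK_X$ is very ample for every
$m\geq331(\log_2n+3)$.
\end{tm}

\pf
The bisectional curvature is negative, so $\Omega^1_X$ is ample and $X$ is
projective. By Corollary \ref{cot} it remains to generate the $1$-jets at a
given point $x$.

Let $D\sim_{\QQ}tK_X$ be given by Proposition \ref{isol}, with $\Delta_0=0$.
Write $m=m_1+m_2$ with integers $m_1,m_2>t+1$. Fix a smooth metric $h$ of
positive curvature on $K_X$. Let $\varphi$ be the logarithm of the squared
norm of the multivalued section defining $D$. It is bounded above, and
$h^te^{-\varphi}$ has semi-positive curvature current.

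Let $\pi:\tilde X\to X$ be the universal cover, with group $\Gamma$, and fix
$z\in\pi^{-1}(x)$. Suppose that the sectional curvature is at most
$-\kappa^2$, and let $\varrho$ be the distance from $z$. The Hessian
Comparison Theorem reads
${\rm Hess}\,\varrho\geq\kappa\coth(\kappa\varrho)\,(ds^2-d\varrho^2)$. It
implies that
$$
g:=2\log\tanh(\kappa\varrho/2)
$$
is plurisubharmonic; see \cite{gw}. Moreover $g\leq0$, and
$g=\log\varrho^2+O(1)$ near $z$.

Let $b$ be either $m_1$ or $m_2$. Let $\sigma$ be a local holomorphic section
of $bK_{\tilde X}$ at $z$. Let $\chi$ be a cut-off function, equal to one near
$z$, whose support meets $\pi^{-1}(\Nklt(D))$ only at $z$. Equip
$(b-1)K_{\tilde X}$ with the singular metric
$$
h^{b-1}e^{-\varphi-(n+1)g}.
$$
Its curvature dominates a positive multiple of the complete K\"ahler form, and
$\bar\partial(\chi\sigma)$ is square-integrable for it. By the
$L^2$-estimates (\cite{de}, Th\'eor\`eme 5.1) there is a square-integrable $u$
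with $\bar\partial u=\bar\partial(\chi\sigma)$.

The section $u$ is holomorphic near $\pi^{-1}(x)$. It vanishes on this set,
and it vanishes to order two at $z$. So $\chi\sigma-u$ is a holomorphic
section which has the $1$-jet of $\sigma$ at $z$ and vanishes at the other
points of $\pi^{-1}(x)$. It is square-integrable for the $\Gamma$-invariant
smooth metric, because $\varphi$ and $g$ are bounded above.

Construct in this way $\sigma_1$ of weight $m_1$ with an arbitrary $1$-jet at
$z$, and $\sigma_2$ of weight $m_2$ with $\sigma_2(z)\neq0$. The product
$\sigma_1\sigma_2$ is integrable. Hence
$$
\sum_{\gamma\in\Gamma}\gamma^*(\sigma_1\sigma_2)
$$
converges locally uniformly and defines a section of $mK_X$. Every term with
$\gamma\neq1$ vanishes to order two at $z$. The $1$-jet of the sum at $x$ is
therefore that of $\sigma_1\sigma_2$ at $z$, which is arbitrary.
\fin

\begin{rmk}
{\rm
The logarithm in these statements counts the rounds in the proof of Theorem
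\ref{crit}. When $r\geq n$, each round uses a bounded multiple of $\det E$.
}
\end{rmk}

\begin{qu}
{\rm
Is there an absolute constant $m_0$ such that $K_X+m_0\det E$ is free whenever
$E$ is ample of rank at least $\dim X$?
}
\end{qu}

\bigskip
\noindent
2020 {\em Mathematics Subject Classification}. 14C20, 14F17, 14F18, 14J60,
32Q05.

\noindent
{\em Key words and phrases}. Ample vector bundle, adjoint linear system,
Fujita's Conjecture, log canonical center, ample cotangent bundle,
pluricanonical embedding.

\end{document}
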